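# Finiteness of threefolds of general type on a six-manifold with nonsingular cubic form

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kotschick asked whether the underlying manifold of a smooth complex projective threefold determines its Chern numbers up to finite ambiguity. We prove this for all threefolds of general type whose cubic form has nonzero discriminant, with no assumption on the minimal model program. In fact, such threefolds on a given topological six-manifold form a bounded family, and so have only finitely many deformation types.

## 1. Introduction

For a smooth complex projective threefold $X$, the Betti numbers bound $c_3$ and $c_1c_2=24\chi(\mathcal O_X)$, but not $c_1^3$. Kotschick [Kot, Problem 1] asked whether $c_1^3$ takes only finitely many values on the projective structures of a fixed six-manifold. Chern numbers can be unbounded for non-Kähler structures [Le] and in higher dimensions [ST1]. The question is listed as open in [BCT].

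The cubic form $F(v)=v^3$ of a closed oriented six-manifold $M$ is *nonsingular* if $v^2\neq0$ for every nonzero $v\in H^2(M,\mathbb C)$. Equivalently, its discriminant is nonzero. The best previous results are the following.

* Schreieder and Tasin gave a positive answer for spin manifolds [ST2] and for smooth Mori fibre spaces [ST3]. In the spin case they also proved finiteness of deformation types in general type.
* For nonsingular $F$, the answer is positive if the minimal model program (MMP) consists only of contractions to points and blow-downs to smooth curves in the smooth locus. This is due to Cascini and Tasin [CT, Corollary 1.5], and to [ST3, Theorem 3] in the uniruled case.
* Cascini and Chen [CC] bounded the change of $c_1^3$ under a flip. They left two problems open: to show that the cubic form after a flip lies in a finite set, and that it remains nonsingular.

We remove all assumptions on the MMP in general type, and obtain a stronger conclusion.

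**Theorem A.** *Let $M$ be a closed oriented topological six-manifold with nonsingular cubic form. The smooth projective threefolds of general type homeomorphic to $M$ form a bounded family. In particular, they have finitely many deformation types, and their Chern numbers take finitely many values.*

This follows from a more precise statement. As in [ST3], the *triple* of a terminal threefold $Z$ consists of $H^2(Z,\mathbb Z)/\text{torsion}$, the cubic form $F_Z$, and the linear form $p_1(Z)=K_Z^2-2c_2(Z)$.

**Theorem B.** *Fix a lattice $\Lambda$ with a cubic form $F$ and a linear form $p$, and fix an integer $b$. Write $uvw$ for the trilinear form associated with $F$, and assume:*

$$\text{the linear form }v^2\text{ is nonzero for every nonzero }v\in V:=\Lambda\otimes\mathbb R. \tag{N}$$

*Let $\mathcal X$ be the class of smooth projective threefolds of general type with $h^{2,0}=0$ and $b_3\le b$, each equipped with an isomorphism from its triple to $(\Lambda,F,p)$. Then:*

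1. *The classes $c_1(X)$ for $X\in\mathcal X$, and the classes of all prime divisors of $X$ contracted by an MMP, lie in a finite subset of $\Lambda$.*
2. *Up to isomorphism, only finitely many triples occur among the varieties appearing in MMPs of members of $\mathcal X$.*
3. *The members of $\mathcal X$ form a bounded family.*

For these threefolds, part 2 gives the finiteness sought in the first problem of [CC] and in [ST3, Question 4]. The proof does not require the intermediate cubic forms to be nonsingular. We do not settle Kotschick's question in Kodaira dimension less than three, or when (N) fails.

**Method.** Studying cubic forms along the MMP is the strategy of [CT]. We treat the whole program at once instead of one step at a time. An MMP gives a basis $u_a$ of $V$ in which $F$ is triangular up to a bounded error, and in which

$$p_1=K_X^2+2\sum_a u_a^2+\text{bounded error}.$$

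If these bases were unbounded in $V$, this identity and the Hodge index theorem would produce a nonzero class of square zero (§5).

The error terms are controlled by local estimates valid in every Kodaira dimension (§3). These use the induction on depth of [CH] and [CC]. A related bound on singularities, in terms of generalized depth, is due to H.-K. Chen [Ch]. Comparisons of log discrepancies along the MMP of a fixed variety appear in [HQZ].

## 2. Conventions and known results

Threefolds are complex, projective, $\mathbb Q$-factorial and terminal, except for the bases of flips and flops. A *step* is a $K$-negative extremal divisorial contraction or a flip. The letter $\nu$ denotes a divisorial valuation, and $A_Z(\nu)$ is its log discrepancy over $Z$.

Our statements concern sets of objects. The notation $O(1)$ and the constants $C$, which may change from line to line, are uniform over the set considered.

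We use the following results.

**(K1) Depth** ([CH], [CZ]; see [CC, §2]). The depth $\operatorname{dep}Z$ is a nonnegative integer, zero exactly when $Z$ is Gorenstein. It increases by at most one under a divisorial contraction and strictly decreases under a flip. If the depth is bounded, there is a fixed $r$ such that $rD$ is Cartier for every Weil divisor $D$. In that case Reid's Riemann–Roch formula gives
$$K_Z\cdot c_2(Z)=-24\chi(\mathcal O_Z)+O(1).$$

**(K2) Factorization** ([CH, Theorem 3.3]; see [CC, 2.6–2.7] and [JC, §2]). Let $Z\dashrightarrow Z'$ be a flip, or a contraction of a divisor $E$ to a curve with $Z$ not Gorenstein along $E$. Over the base of the contraction there is a chain
$$Z\leftarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_k\to Z^\sharp,\qquad k\le\operatorname{dep}Z+1,\qquad \operatorname{dep}Y_j<\operatorname{dep}Z.$$
Here $Y_1\to Z$ contracts a divisor to a point, the first dashed arrow is a flip or a flop, the others are flips, and $Y_k\to Z^\sharp$ is a divisorial contraction. For a flip, $Z^\sharp=Z'$. Otherwise $Y_k\to Z^\sharp$ contracts a divisor to a curve, and $Z^\sharp\to Z'$ is a divisorial contraction to a point.

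**(K3) Flops** preserve the analytic singularities [Ko1, Theorem 2.4], the log discrepancies, and $K^3$.

**(K4) Contractions to curves.** If $Z\to Z'$ contracts $E$ to a curve $\Gamma$, then outside finitely many points of $Z'$ it is the blow-up of a smooth curve in a smooth threefold. Suppose $Z$ is Gorenstein along $E$. Then $Z'$ is smooth along $\Gamma$, locally $\Gamma=\{z=\varphi(x,y)=0\}$, and $Z$ is the blow-up of $\Gamma$ ([Cu, Theorem 4]; see [JC, §3]).

**(K5) Change of $K^3$** [CC, Lemma 3.6 and Proposition 3.7]. For flips and divisorial contractions to points with $\operatorname{dep}Z$ bounded, $K_Z^3-K_{Z'}^3=O(1)$. For a contraction of $G$ to a point with discrepancy $\alpha$, this difference is $\alpha^3G^3$. By (K1), both $\alpha$ and $G^3$ are therefore bounded above and bounded away from zero.

**(K6) Effective very ampleness** [Ko2, Theorem 1.1 and Lemma 1.2]. There is a universal $k$ such that $kL$ is very ample whenever $L$ is Cartier and both $L$ and $L-K_Z$ are ample.

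**(K7) Minimal models.** A smooth threefold of general type has volume at most $6b_2+36b_3$ [CT, Theorem 1.2]. Minimal threefolds of general type with bounded volume form a bounded family [MST].

### Formulas for one step

For a flip $Z\dashrightarrow Z'$ over $W$, identify the real spaces $N^1(Z)$ and $N^1(Z')$ by strict transform. Let $\lambda$ be the linear form with kernel $N^1(W)$ and $\lambda(K)=1$. A general very ample divisor on $W$ misses the images of the flipping curves. Hence triple products with a factor in $N^1(W)$ agree on $Z$ and $Z'$, as do the values of $c_2$ on $N^1(W)$. In particular,
$$F_Z=F_{Z'}+(K_Z^3-K_{Z'}^3)\lambda^3. \tag{2.1}$$
If $D$ is the strict transform of a $\mathbb Q$-divisor $D'$ on $Z'$, then $D-\lambda(D)K$ is pulled back from $W$. Therefore
$$\nu(D)=\nu(D')+\lambda(D)\bigl(A_{Z'}(\nu)-A_Z(\nu)\bigr). \tag{2.2}$$

For a divisorial contraction $f\colon Z\to Z'$, write $K_Z=f^*K_{Z'}+\alpha E$ and $\Gamma=f(E)$. Put $v\cdot\Gamma=0$ if $\Gamma$ is a point. Then
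$$A_{Z'}(\nu)-A_Z(\nu)=\alpha\,\nu(E), \tag{2.3}$$
$$(f^*v+tE)^3=v^3-3t^2\,v\cdot\Gamma+t^3E^3,\qquad c_2(Z)\cdot f^*v=c_2(Z')\cdot v+v\cdot\Gamma. \tag{2.4}$$
The last formula follows by restricting to a general very ample surface in $Z'$, whose preimage is its blow-up at its intersection with $\Gamma$. If $\Gamma$ is a curve, then $\alpha=1$ and
$$K_ZE^2=E^3-K_{Z'}\cdot\Gamma,\qquad K_Z^3-K_{Z'}^3=K_ZE^2-2K_{Z'}\cdot\Gamma. \tag{2.5}$$

## 3. Local estimates

A set of germs is *bounded* if there is one morphism of complex schemes of finite type such that each germ is analytically isomorphic to a germ of a fibre. A set of threefolds has *bounded singularities* if their depths, their numbers of singular points, and their germs are bounded.

A set of effective $\mathbb Q$-divisors $D$ on threefolds $Z$ is *tame* if
$$\nu(D)\le C A_Z(\nu)\quad\text{for all }\nu.$$

Fix $r$ with $rK_Z$ Cartier. The *Nash ideal* $\mathfrak n_Z$ is defined by writing the image of $(\Omega_Z^3)^{\otimes r}\to\mathcal O_Z(rK_Z)$ as $\mathfrak n_Z\mathcal O_Z(rK_Z)$. A bar over an ideal denotes integral closure.

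**Lemma 3.1.** *A set of terminal threefold germs $(Z,x)$ of index dividing $r$ is bounded if and only if $\mathfrak m_x^C\subset\overline{\mathfrak n_Z}$ for a uniform $C$.*

*Proof.* The Jacobian ideal $\operatorname{Jac}_Z=\operatorname{Fitt}_3\Omega_Z$ commutes with base change. In a bounded set of isolated singularities its colength is therefore bounded. Since $\operatorname{Jac}_Z^r\subset\overline{\mathfrak n_Z}$ [EM, §9], the condition is necessary.

Conversely, assume the condition. The index-one cover is a hypersurface $\widehat Z=\{\phi=0\}\subset\mathbb C^4$ of multiplicity at most two, with a linear action of a cyclic group of order dividing $r$. Let $\widehat{\mathfrak m}$ be its maximal ideal, and let $J\subset\mathcal O_{\widehat Z}$ be generated by the partial derivatives of $\phi$.

The image of $\Omega^3_{\widehat Z}$ in $\omega_{\widehat Z}$ is $J\omega_{\widehat Z}$, and the cover is étale in codimension one. Thus $\mathfrak n_Z\mathcal O_{\widehat Z}\subset J^r$. We also have $\widehat{\mathfrak m}^{\,r}\subset\overline{\mathfrak m_x\mathcal O_{\widehat Z}}$. It follows that $\widehat{\mathfrak m}^{\,C}\subset\overline J$. As $\widehat Z$ is Cohen–Macaulay, its Tjurina number satisfies
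$$\dim\mathcal O_{\widehat Z}/J\le e(J)\le 2C^3,$$
where $e$ is the Hilbert–Samuel multiplicity.

By finite determinacy, which holds equivariantly by averaging over the group, we may replace $\phi$ by a Taylor polynomial of bounded degree. There are finitely many possible linear actions, so the germs are bounded. ∎

**Lemma 3.2.** *Consider a set of divisorial contractions $f\colon Z\to Z'$ of a divisor $G$ to a point $x$, with $\operatorname{dep}Z$ bounded. The $Z$ have bounded singularities if and only if the $Z'$ do. In that case $A_{Z'}\le CA_Z$.*

*Proof.* Apply (K6) to $f^*H-rG$, with $H$ sufficiently ample. This gives a fixed $k$ such that $-kG$ is $f$-very ample. Hence $Z$ is the blow-up of
$$\mathfrak a=f_*\mathcal O_Z(-kG)\supset\mathfrak m_x^k.$$

Suppose the $Z'$ have bounded singularities. The ideals containing $\mathfrak m_x^k$ are parametrized by a scheme of finite type. After stratifying that scheme, blowing up commutes with passage to fibres. So the germs of $Z$ along $G$ are bounded, as is the number of singular points on $G$.

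Stratifying further and resolving in families gives log resolutions on which the pullback of $kG$ has bounded coefficients. Since $Z$ is terminal, $G$ is tame. Now (2.3) and (K5) give $A_{Z'}\le CA_Z$.

Conversely, suppose the $Z$ have bounded singularities. Work near a point of $G$ where $s\in\mathfrak a$ generates $\mathfrak a\mathcal O_Z$. There $\Omega_Z$ is generated by forms from $Z'$ and the forms $d(s'/s)$ with $s'\in\mathfrak a$. So $s^6\Omega_Z^3$ lies in the image of $f^*\Omega_{Z'}^3$. Since $f^*\mathcal O(rK_{Z'})\subset\mathcal O(rK_Z)$, we get
$$s^{6r}\mathfrak n_Z\subset\mathfrak n_{Z'}\mathcal O_Z.$$
Lemma 3.1 gives $s^C\in\overline{\mathfrak n_Z}$. The valuative criterion for integral closure then yields
$$\mathfrak m_x^{k(6r+C)}\subset\mathfrak a^{6r+C}\subset\overline{\mathfrak n_{Z'}}$$
at $x$. Apply Lemma 3.1 again. ∎

**Lemma 3.3.** *For a set of flips $Z\dashrightarrow Z'$ of bounded depth and tame divisors $D$ on $Z'$, we have $\lambda(D)\ge-C$.*

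*Proof.* The pair $(Z',\varepsilon D)$ is klt for a fixed $\varepsilon>0$. Suppose $1+\varepsilon\lambda(D)<0$. The bound on lengths of extremal rays [Ka] gives a flipped curve $\ell$ with
$$-6\le(K_{Z'}+\varepsilon D)\cdot\ell=(1+\varepsilon\lambda(D))\,K_{Z'}\cdot\ell.$$
Since $K_{Z'}\cdot\ell\ge1/r$, we obtain $1+\varepsilon\lambda(D)\ge-6r$. ∎

**Proposition 3.4.** *Consider a set of steps $Z\dashrightarrow Z'$ in which the $Z$ have bounded singularities. Then:*

*(a) The $Z'$ have bounded singularities.*

*(b) $A_{Z'}(\nu)\le CA_Z(\nu)$ for all $\nu$.*

*(c) If the step contracts $E$ to a curve $\Gamma$ of geometric genus $g$, then $K_ZE^2=-2g+O(1)$.*

*Proof.* Contractions to points are covered by Lemma 3.2.

Suppose next that $E$ is contracted to a curve and $Z$ is Gorenstein along $E$. Part (a) follows from (K4). Above a singular point of $\Gamma=\{z=\varphi(x,y)=0\}$, the threefold $Z$ has the singularity $zu=\varphi(x,y)$, whose Tjurina number is that of $\varphi$. Thus $\Gamma$ has boundedly many singular points, and by finite determinacy their multiplicities and $\delta$-invariants are bounded. Adjunction for the local complete intersection $\Gamma$ gives
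$$K_ZE^2=2-2p_a(\Gamma)=-2g+O(1),$$
which is (c).

For (b) in this case, let $\mu$ bound the multiplicities. The pair $(\mathbb C^3,\{z=0\}+\frac1\mu\{\varphi=0\})$ is log canonical, so $A_{Z'}(\nu)\ge(1+\frac1\mu)\nu(I_\Gamma)$. Since $\nu(I_\Gamma)=\nu(E)$, formula (2.3) gives $A_{Z'}\le(\mu+1)A_Z$.

These cases include all steps of depth zero. For the remaining cases, we induct on the bound for the depth and use (K2).

By Lemma 3.2, $Y_1$ has bounded singularities. Each later arrow in the chain from $Y_1$ to $Z'$ is a flop, a step of smaller depth, or a contraction to a point. By (K3), induction and Lemma 3.2, each satisfies (a) and (b). The chain has bounded length, and $A_{Y_1}\le A_Z$. This proves (a) and (b), and also shows that
$$A_{Z'}\le CA_{Y_j}\quad\text{for all }j. \tag{3.1}$$

It remains to prove (c). Let $G$ be the exceptional divisor of $Y_1\to Z$, and use the same letters for the strict transforms of $E$ and $G$. The map $Z^\sharp\to Z'$ contracts $G$ to a point, say with discrepancy $\alpha$. The map $Y_k\to Z^\sharp$ contracts $E$ to the strict transform $\Gamma^\sharp$ of $\Gamma$. We claim that
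$$G\cdot\Gamma^\sharp=O(1). \tag{3.2}$$

We have $K_{Y_j/Z'}=E+\alpha G$, so (3.1) shows that $E$ and $G$ are tame on every $Y_j$. For each flip in the chain, Lemma 3.3 bounds $\lambda(E)$ and $\lambda(G)$ from below. Since $\lambda(E)+\alpha\lambda(G)=1$, it follows that $\lambda(G)=O(1)$. By (2.1) and (K5), the flip changes $K^2G$ by $O(1)$. A flop does not change $K^2G$.

By (K5), $K_{Y_1}^2G$ and $K_{Z^\sharp}^2G$ are bounded. Hence so is
$$G\cdot\Gamma^\sharp=K_{Z^\sharp}^2G-K_{Y_k}^2G,$$
which proves (3.2).

Every arrow in the factorization other than $Y_k\to Z^\sharp$ changes $K^3$ by $O(1)$. Applying (2.5) to the two contractions of $E$ therefore gives
$$K_ZE^2=K_{Y_k}E^2-2\alpha\,G\cdot\Gamma^\sharp+O(1).$$
Part (c) follows from (3.2) and induction. ∎

**Lemma 3.5.** *If a step in an MMP of a smooth threefold $X$ contracts $E$ to a curve $\Gamma$ of geometric genus $g$, then $2g\le b_3(X)$.*

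*Proof.* Assume $g>0$. An open subset of $E$, lying in the smooth locus, is a $\mathbb P^1$-bundle over a smooth open subset $\Gamma^\circ\subset\Gamma$. Its normal bundle has negative degree on the fibres.

After shrinking $\Gamma^\circ$, this remains true for the strict transform of $E$ on each earlier model. Indeed, flipped curves are rational and cannot dominate $\Gamma$, so a general fibre misses them. It also misses any given point. The only other possibility near a general fibre is the blow-up of a smooth curve contained in $E$. This leaves $E$ unchanged there and lowers the degree of its normal bundle.

Let $-e<0$ be that degree on $X$. The preimages of loops $\sigma,\tau$ in $\Gamma^\circ$ are 3-cycles in $X$, and their intersection number is $\pm e\,(\sigma\cdot\tau)$, with a universal sign. The intersection form on $H_1(\Gamma^\circ)$ has rank $2g$, which proves the lemma. ∎

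## 4. The basis attached to an MMP

We first record a standard fact about families.

**Lemma 4.1.** *A bounded set of projective varieties with $H^2(\mathcal O)=0$ consists of fibres of finitely many flat projective families, each carrying finitely many relatively very ample line bundles that span $N^1$ of those fibres.*

*Proof.* By Noetherian induction, it suffices to treat an open subset of an irreducible base in which the given fibres are dense. The geometric generic fibre has $H^2(\mathcal O)=0$. By the exponential sequence, very ample classes span its second cohomology. These line bundles extend over the family after shrinking and a finite base change. They span the second cohomology of every fibre over an open set on which the family is topologically locally trivial. ∎

**Proposition 4.2.** *Let $X$ range over smooth projective threefolds of general type with $h^{1,0}=h^{2,0}=0$ and bounded Betti numbers, each with a chosen MMP. Put $\Lambda=H^2(X,\mathbb Z)/\mathrm{torsion}$ and $V=\Lambda\otimes\mathbb R=N^1(X)$. There is a basis $u_1,\dots,u_n$ of $V$ with the following properties, where $w_c=\max_{a<c}|u_au_c^2|$ and $w_1=0$.*

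* **(F1)** *For a fixed positive integer $d$, we have $d\Lambda\subset\bigoplus_a\mathbb Zu_a\subset d^{-1}\Lambda$.*
* **(F2)** *We have $u_au_bu_c=O(1)$ whenever $a,b<c$, and $u_c^3=O(1+w_c)$.*
* **(F3)** *The coordinates of $K=K_X$ are bounded, and the linear form $K^2+2\sum_au_a^2-p_1(X)$ is bounded on each $u_c$.*
* **(F4)** *There are prime divisors $D_a$ on $X$ with classes $D_a=u_a+\sum_{c>a}O(1)\,u_c$. They include all divisors contracted by the MMP.*

*Proof.* Write the MMP as $X=X_0\dashrightarrow\cdots\dashrightarrow X_N=Y$. By (K1), $N\le2b_2(X)$ and all depths are at most $b_2(X)$. By induction on $i$, Proposition 3.4 applies to every step.

**Step 1: the minimal model.** By (K7), $Y$ lies in a bounded family. Use Lemma 4.1 to choose a basis $u_1,\dots,u_m$ of $N^1(Y)$ consisting of very ample classes defined in these families. After stratification, we also have resolutions $\widetilde Y\to Y$ in families that are isomorphisms over the smooth locus.

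The numbers $u_au_bu_c$, $K_Yu_au_b$ and $c_2(Y)u_a$, computed on $Y$, are then bounded. The integer matrix $(u_1u_au_b)$ is nondegenerate by the Hodge index theorem. Hence $K_Y$ has bounded coordinates, and the coordinates of any Weil divisor on $Y$ have bounded denominators.

Effective $\mathbb Q$-divisors on $Y$ with bounded coordinates are tame. Indeed, their pullbacks to $\widetilde Y$ have bounded degree, and hence bounded multiplicity at every point. This gives $\nu(D)\le CA_{\widetilde Y}(\nu)\le CA_Y(\nu)$.

Choose prime divisors $U_a$ representing $u_a$. The class $K_Y$ is nef and $K_Y^3\ge r^{-3}$. By the numerical criterion for bigness [La, Theorem 2.2.15], there are a fixed $q>0$ and an effective $\mathbb Q$-divisor $B$ with
$$qK_Y\equiv B+U_1+\dots+U_m. \tag{4.1}$$
The divisors $B,U_1,\dots,U_m$ are tame.

**Step 2: the basis.** Transport divisors and classes from each $X_{i+1}$ to $X_i$, by pullback under a divisorial contraction and by strict transform under a flip. This identifies the spaces $N^1(X_i)$ with the members of a flag
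$$N^1(Y)=V_m\subset V_{m+1}\subset\dots\subset V_n=V.$$
For $c>m$, let $U_c$ be the exceptional divisor of the contraction corresponding to $V_{c-1}\subset V_c$. Let $u_c$ be its class and $\alpha_c$ its discrepancy. The $\alpha_c$ are bounded above and bounded away from zero.

A model with $N^1=V_c$ has canonical class
$$K_Y+\sum_{m<a\le c}\alpha_au_a. \tag{4.2}$$
In particular, $K_X$ has bounded coordinates.

Let $t_1,\dots,t_n$ be the dual basis. Pushforward of divisors is the coordinate projection $V\to V_c$. Each pullback introduces denominators dividing $r$. Together with Step 1, this proves (F1).

**Step 3: the flips are bounded in this basis.** We show, by induction from $Y$ towards $X$, that the transports of $B$ and of the $U_a$ are tame, and that each flip has $\lambda(u_a)=O(1)$.

At a divisorial contraction, Proposition 3.4(b) shows that pullbacks of tame divisors are tame. Together with (2.3), it also shows that the new exceptional divisor is tame.

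At a flip with $N^1=V_c$, Lemma 3.3 bounds $\lambda(B)$ and all $\lambda(u_a)$ with $a\le c$ from below. By (4.1) and (4.2),
$$1=\frac1q\Bigl(\lambda(B)+\sum_{a\le m}\lambda(u_a)\Bigr)+\sum_{m<a\le c}\alpha_a\lambda(u_a).$$
All coefficients are positive, bounded, and bounded away from zero. So these values of $\lambda$ are also bounded above. By (2.2) and Proposition 3.4(b), tameness persists across the flip.

Let $D_a$ be the strict transform of $U_a$ on $X$. At the contraction with index $c>a$, the new strict transform is the pullback of the previous one minus a multiple of $U_c$. The previous strict transform is at most the transport of $U_a$, so it is tame. The multiple therefore lies between $0$ and $C(1+\alpha_c)$. This proves (F4).

**Step 4: the cubic form.** Extend all forms on $V_c$ to $V$ by the coordinate projection. In the rest of this proof, a form is $O(1)$ if its coefficients in the $t_a$ are bounded.

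Let $I$ be the set of indices $c$ for which $U_c$ is contracted to a curve. For $c\in I$, let $\gamma_c$ be the linear form given by the degree on that curve. It involves only $t_1,\dots,t_{c-1}$. Put $k_c=\gamma_c(K_X)$.

By (2.5), Proposition 3.4(c) and Lemma 3.5, the cube of $U_c$ on the model from which it is contracted is $k_c+O(1)$. Now add up (2.1) and (2.4) over the MMP. By Steps 1 and 3 and (K5), the contributions of $Y$, of the flips, and of the contractions to points are bounded. Thus
$$F_X=\sum_{c\in I}t_c^2\,(k_ct_c-3\gamma_c)+O(1). \tag{4.3}$$

Every monomial in this sum has its largest index repeated, which gives the first assertion of (F2). Polarizing (4.3) gives the following identities of linear forms:
$$u_c^2=k_ct_c-\gamma_c+O(1)\quad(c\in I),\qquad u_c^2=O(1)\quad(c\notin I). \tag{4.4}$$
The coefficients of $\gamma_c$ are therefore $O(1+w_c)$. Since $K_X$ has bounded coordinates, $k_c=O(1+w_c)$. This completes (F2).

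**Step 5: the Pontryagin class.** Consider $c_2(X_i)-c_2(X_{i+1})$ as a linear form on $N^1(X_i)$. By (K1), its value on $K_{X_i}$ is bounded.

* For a flip, it vanishes on $\ker\lambda$, so it is $O(1)\lambda$.
* For a contraction to a point, it vanishes on $V_{c-1}$, so it is $O(1)t_c$.
* For a contraction to a curve, it agrees with $\gamma_c$ on $V_{c-1}$ by (2.4). Since $t_c(K_{X_i})=1$, it equals $\gamma_c-k_ct_c+O(1)t_c$.

Summing and using (4.4), we obtain
$$c_2(X)=\sum_{c\in I}(\gamma_c-k_ct_c)+O(1)=-\sum_au_a^2+O(1).$$
Since $p_1=K^2-2c_2$, this proves (F3). ∎

## 5. Compactness

**Proposition 5.1.** *Fix $(\Lambda,F,p)$ satisfying (N). As $X$ ranges over threefolds as in Proposition 4.2 whose triples are identified with $(\Lambda,F,p)$, only finitely many bases $(u_a)$ of $V$ occur.*

*Proof.* Fix a Euclidean norm $|\cdot|$ on $V$, and the dual norm on $V^*$. Put
$$T=\max_a|u_a|,\qquad R=\max_a|t_a|.$$
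By (F1), it suffices to bound $T$. Suppose $T\to\infty$ along a sequence. After passing to a subsequence, either $T^2=O(R)$ or $R/T^2\to0$. In each case we construct a nonzero class of square zero.

**Case 1: $T^2=O(R)$.** By the definition of $R$, there is a vector $x=\sum x_au_a$ with $\max_a|x_a|=1$ and $|x|=1/R$. Since $F$ is fixed,
$$x\,u_au_b=O(T^2/R)=O(1),\qquad x^2u_a=O(T/R^2)\to0. \tag{5.1}$$
For $a<c$, property (F2) gives $x\,u_au_c=x_c\,u_au_c^2+O(1)$. Hence
$$|x_c|(1+w_c)=O(1). \tag{5.2}$$

Pass to a subsequence on which each $x_a$ converges to some $f_a$, and each $w_c$ is bounded or tends to infinity. Let $J=\{c:w_c\to\infty\}$. By (5.2), $f_c=0$ for $c\in J$. Write
$$x=y+z,\qquad y=\sum_{a\notin J}x_au_a,\qquad z=\sum_{a\in J}x_au_a.$$

We claim that $y^2u_c\to0$ for every $c$. We have
$$y^2u_c=x^2u_c-2xzu_c+z^2u_c.$$
The first two terms tend to zero by (5.1). The last is a sum of terms $x_ax_b\,u_au_bu_c$ with $a,b\in J$. If the largest of $a,b,c$ occurs only once, then $u_au_bu_c$ is bounded and the term tends to zero. Otherwise the largest index occurs among $a,b$, say it is $b$. Then $x_b\,u_au_bu_c$ is bounded by (F2) and (5.2), while $x_a\to0$. This proves the claim.

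For $a,b\notin J$ and any $c$, the number $u_au_bu_c$ is bounded by (F2), because a repeated largest index must occur among $a,b$. By (F1), these numbers have bounded denominators. We may therefore assume that they are constant along the sequence.

Now take any one basis in the sequence and put $f=\sum_{a\notin J}f_au_a$. This class is nonzero, since $\max|f_a|=1$. For every $c$,
$$f^2u_c=\lim y^2u_c=0.$$
So $f^2=0$, contradicting (N).

**Case 2: $R/T^2\to0$.** A linear form that is bounded on the $u_a$ has norm $O(R)$. For $a<c$, property (F2) therefore gives
$$\bigl|u_au_c-(u_au_c^2)\,t_c\bigr|=O(R).$$
By (F1), $|t_c|$ is bounded away from zero. Hence $w_c=O(T^2)$, and by (F2) all the numbers $u_au_bu_c$ are $O(T^2)$.

Pass to a subsequence on which the limits
$$\bar u_a=\lim u_a/T,\qquad \bar D_a=\lim D_a/T,\qquad \bar K=\lim K/T$$
exist. Let $P$ be the span of the $\bar u_a$. It is nonzero, it contains $\bar K$, and by (F4) it is also spanned by the $\bar D_a$. The estimate just obtained shows that the trilinear form vanishes on $P\times P\times P$. Dividing (F3) by $T^2$ gives
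$$\bar K^2+2\sum_a\bar u_a^2=0\quad\text{in }V^*. \tag{5.3}$$

By the Hodge index theorem on a resolution of $D_a$, the quadratic form $v\mapsto D_av^2$ has at most one positive eigenvalue. The same holds for the limit $v\mapsto\bar D_av^2$. The subspace $P$ is totally isotropic for this form, so its image modulo the kernel of the form has dimension at most one. In other words, $\bar D_a\cdot P\subset V^*$ has dimension at most one. If $\bar D_a\ne0$, then $\bar D_a^2\ne0$ by (N), and so
$$\bar D_a\cdot P=\mathbb R\,\bar D_a^2. \tag{5.4}$$

Group the nonzero $\bar D_a$ according to the line $\mathbb R\bar D_a^2$. Let $\mathbb R\theta_1,\dots,\mathbb R\theta_s$ be the distinct lines, and let $P_1,\dots,P_s$ be the spans of the groups. Then $P=\sum P_i$, and (5.4) gives
$$P_i\cdot P_i\subset\mathbb R\theta_i,\qquad P_i\cdot P_j\subset\mathbb R\theta_i\cap\mathbb R\theta_j=0\quad(i\ne j).$$

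For $v\in P_i$, write $v^2=Q_i(v)\theta_i$. By (N), the quadratic form $Q_i$ is definite. Choose the sign of $\theta_i$ so that $Q_i$ is positive. The square of a nonzero element of $P$ is then a combination of the $\theta_i$ with nonnegative coefficients, not all zero. So (5.3) gives
$$\sum_i\beta_i\theta_i=0,\qquad \beta_i\ge0\text{ and not all zero}.$$

Choose $v_i\in P_i$ with $Q_i(v_i)=\beta_i$, and put $v=\sum v_i$. Then $v^2=\sum\beta_i\theta_i=0$. On the other hand, $v\,v_i=\beta_i\theta_i\ne0$ for some $i$, so $v\ne0$. This again contradicts (N). ∎

## 6. Proofs of the theorems

### Theorem B, parts 1 and 2

A nonzero holomorphic one-form $\eta$ would give a nonzero real class $i\eta\wedge\bar\eta$ of square zero. Hence $h^{1,0}=0$ for every $X\in\mathcal X$, and Propositions 4.2 and 5.1 apply to every MMP of $X$.

Only finitely many bases $(u_a)$ occur. The integral classes $K_X$ and $D_a$ have bounded coordinates in these bases. This proves part 1.

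The $w_c$ are now bounded, so by (4.4) the $\gamma_c$ and $k_c$ are bounded. Steps 4 and 5 of Proposition 4.2 then bound $F_{X_i}$ and $c_2(X_i)$ for every $i$, and (4.2) bounds $K_{X_i}$. All these have bounded denominators.

Terminal singularities are rational, so $H^1(\mathcal O_{X_i})=H^2(\mathcal O_{X_i})=0$. Thus $H^2(X_i,\mathbb Z)/\text{torsion}$ is the lattice of Cartier classes in $N^1(X_i)=V_c$. For a fixed $d'$, it lies between $d'\bigoplus_{a\le c}\mathbb Zu_a$ and $V_c\cap\frac1{d'}\Lambda$. There are only finitely many such lattices. This proves part 2.

### Theorem B, part 3

We first make an observation. Suppose a fixed rational class $h$ is ample on a set of our models, and their canonical class is also fixed. Multiply $h$ by a fixed integer to make it Cartier. Then $K+7h$ is ample by the cone theorem, and (K6) applies to $r(K+7h)$. So these models have a common *very* ample class.

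We will show that every sequence in $\mathcal X$ has a subsequence with a common ample class in $\Lambda$. Since $\Lambda$ is countable, some finite subset of $\Lambda$ then contains an ample class of every member of $\mathcal X$. By part 1 and the observation, the members have projective embeddings of bounded degree, which proves part 3.

Take a sequence, and choose an MMP and a basis for each member. The forms $\lambda$ are bounded. They also have bounded denominators, since each flipping ray contains a curve with $-6\le K\cdot\ell<0$. After passing to a subsequence, we may assume that the following are constant: the types of the steps, the basis, the forms $\lambda$ and $F_{X_i}$, and the classes $K_{X_i}$.

We construct a common rational ample class on the $X_i$ by descending induction on $i$, passing to subsequences as needed. On $Y$ we take $u_1$. Suppose we have a common ample class $h$ on the $X_{i+1}$. By the observation, we may assume it is very ample.

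**Divisorial contractions.** Let $E$ be contracted to $\Gamma$. Put $e=h\cdot\Gamma$ if $\Gamma$ is a curve, and $e=1$ if it is a point. This number is constant along the sequence.

Hypersurfaces of degree $e$ cut out $\Gamma$ set-theoretically, and scheme-theoretically at its smooth points. For a curve one may use cones over $\Gamma$. Hence the base locus of $|eh-E|$ lies in finitely many fibres of the contraction. Since $-E$ is relatively ample, $eh-E$ is nef, and $(e+1)h-E$ is ample.

**Flips.** Write $Z_k$ for the model $X_{i+1}$ of the $k$-th member, and $Z_k\to W_k$ for the flipped contraction. The $Z_k$ form a bounded set. By Lemma 4.1, we may assume they are the fibres at points $s_k$ of one flat projective family $\mathcal Z\to S$, polarized by $h$, with line bundles $\mathcal L_j$ spanning $N^1(Z_k)$.

The numbers $h^2\mathcal L_j$ and $h\mathcal L_j^2$ are bounded. By the Hodge index theorem for the fixed form $F_{X_{i+1}}$, the classes of the $\mathcal L_j|_{Z_k}$ in $V$ are bounded. They have bounded denominators, so we may assume they are independent of $k$.

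Replace $S$ by a minimal closed subset containing $s_k$ for infinitely many $k$, and keep only those indices. Every nonempty open subset of $S$ now contains all but finitely many $s_k$.

Fix one member, say $Z_1$. Choose sufficiently ample and divisible classes on $W_1$ that span $N^1(W_1)=\ker\lambda$. Their pullbacks to $Z_1$ are globally generated. They have vanishing $H^1$, because $W_1$ has rational singularities. As $H^1(\mathcal O_{Z_1})=0$, numerically trivial line bundles are torsion. We may therefore take these pullbacks to be the restrictions of integral combinations $\mathcal G_j$ of the $\mathcal L_j$.

By cohomology and base change, the $\mathcal G_j$ are globally generated after shrinking $S$ to an affine neighbourhood of $s_1$. Their classes $g_j$ span $\ker\lambda$ and are nef on each remaining $Z_k$. They are pulled back from $W_k$, so they are also nef on the corresponding $X_i$. Put $\mathcal G=\bigotimes_j\mathcal G_j$ and $g=\sum_jg_j$. The morphism defined by $\mathcal G$ contracts exactly the flipped curves of $Z_k$. On $\overline{NE}(X_i)$, the class $g$ vanishes exactly on the flipping ray.

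Let $\mathcal U\subset\mathcal Z$ be the open set on which this morphism is quasi-finite and $\mathcal Z\to S$ is smooth. Then $\mathcal G|_{\mathcal U}$ is ample, so $\mathcal G^{e}\otimes\omega_{\mathcal U/S}^{-1}$ is globally generated for some fixed $e>0$.

The fibre of $\mathcal U$ over $s_k$ is also an open subset of the corresponding $X_i$. Its complement there consists of the flipping curves and finitely many points, and sections extend across it by normality. So the base locus of $|eg-K_{X_i}|$ contains no curves other than flipping curves, on which $eg-K_{X_i}$ is positive. Hence this class is nef. By Kleiman's criterion, $(e+1)g-K_{X_i}$ is ample.

This completes the induction and the proof of Theorem B. ∎

### Theorem A

Let $X$ be a smooth projective threefold of general type homeomorphic to $M$. Every class in $H^{2,0}(X)$ has square zero, so nonsingularity of the cubic form gives $h^{2,0}(X)=0$. It also gives (N).

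Rational Pontryagin classes are homeomorphism invariants [No]. Thus, up to the choice of orientation, $M$ determines both the triple of $X$ and $b_3(X)$. By Theorem B, these threefolds form a bounded family. They are therefore fibres of finitely many smooth projective families over connected bases. In each such family the deformation type and the Chern numbers are constant. ∎
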